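\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{claim*}{Claim}
\numberwithin{equation}{thm}

\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\cX{\mathcal{X}}
\def\db{\mathrm{D^b}}
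\def\dqc{\mathrm{D_{qc}}}
\def\rD{\mathrm{D}}
\def\tsp{\operatorname{Spec}_{\triangle}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\gr}{gr}
\def\Th{\operatorname{\mathbf{Th}}}
\def\Spcl{\operatorname{\mathbf{Spcl}}}

\begin{document}
\title[Thick subcategories and derived equivalences]{Lattices of thick subcategories determine derived categories of K3 surfaces and abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

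\begin{abstract}
Let $X$ be a complex projective K3 surface, or an abelian variety or any other homogeneous projective variety of dimension at least two.
We prove that a smooth projective variety whose derived category has the same abstract lattice of thick subcategories as that of $X$ is a Fourier--Mukai partner of $X$, up to an automorphism of $\CC$.
For an arbitrary smooth projective variety, we show that this lattice determines the dimension.
The main step is a converse to Matsui's immersion theorem: if a positive multiple of $-K_X$ is effective, then a finite localization of $\db(X)$ which has the lattice of an affine variety of dimension $\dim X$ is generically the twisted derived category of a variety.
\end{abstract}

\maketitle

\section{Introduction}

The thick subcategories of a triangulated category $\cT$ form a lattice $\Th(\cT)$, and a basic question is how much of $\cT$ this lattice remembers.
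In the presence of a tensor product there is a good answer: by Balmer's theory \cite{Bal05}, the thick tensor ideals of the derived category $\db(X)$ of a smooth variety recover the Zariski space of $X$.
The tensor product, however, is exactly what a Fourier--Mukai equivalence forgets.
For this reason Matsui \cite{Mat21} built a space $\tsp(\cT)$ from the lattice $\Th(\cT)$ alone, and proved the following result.

\begin{thm}[{Matsui}]\label{matsui}
Let $X$ be a smooth projective variety.
Every Fourier--Mukai partner of $X$ is homeomorphic to a subspace of $\tsp(\db(X))$.
\end{thm}

\noindent
Much of the later work asks for a converse, that is, for a way of recognizing the partners inside the spectrum.
It uses additional data, namely a structure sheaf made from centers \cite{Mat23, IM24} or the action of the Serre functor \cite{HO22, Ito23}.
This gives a new proof of the Bondal--Orlov theorem \cite{IM24}.
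When $K_X$ is trivial the Serre functor acts trivially, and the spectrum can have points lying on no partner \cite{HO24, Mk25}.
Little is known about the bare lattice.
It is not distributive for a projective variety of positive dimension \cite{JS26}, and its computation is in general regarded as out of reach \cite{Ste26}.

In this paper we show that the bare lattice is nevertheless a complete derived invariant of K3 surfaces and of abelian varieties of dimension at least two.
A {\it conjugate} of a complex variety is its base change along an automorphism of $\CC$.
Conjugate varieties are isomorphic as schemes, so no lattice can distinguish them.

\begin{thm}[Theorem \ref{torelli}]\label{main1}
Let $X$ be a complex projective K3 surface, or a homogeneous complex projective variety of dimension at least two (e.g., an abelian variety or a flag variety).
The following are equivalent for a smooth complex projective variety $Y$.
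\begin{enumerate}[\rm(i)]
\item The lattices $\Th(\db(X))$ and $\Th(\db(Y))$ are isomorphic.
\item The triangulated categories $\db(X)$ and $\db(Y)$ are equivalent, not necessarily $\CC$-linearly.
\item A conjugate of $Y$ is a Fourier--Mukai partner of $X$.
\end{enumerate}
\end{thm}

\noindent
The isomorphism in (i) is only an order-preserving bijection with order-preserving inverse.
It need not come from a functor, and it need not respect orthogonality, Serre functors or structure sheaves.
The theorem fails for elliptic curves; see Example \ref{ell}.

We do not classify the thick subcategories.
Instead we study the {\it charts} of $\db(X)$.
A chart consists of a finitely generated thick subcategory $\cC$, a smooth quasi-affine variety $U$, and an isomorphism of $\Th(\db(X)/\cC)$ with the lattice of specialization-closed subsets of $U$.
Theorem \ref{matsui} comes from the fact that the affine open subsets of the partners of $X$ are charts.
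Our second result goes in the opposite direction, and its second part applies to Calabi--Yau and hyperk\"ahler varieties of any dimension.

\begin{thm}[Theorems \ref{dim}, \ref{generic} and Corollary \ref{bir}]\label{main2}
Let $X$ be a smooth complex projective variety of dimension $n$, and let $(\cC,U)$ be a chart of $\db(X)$.
\begin{enumerate}[\rm(1)]
\item One has $\dim U\le n$. In particular, $\Th(\db(X))$ determines $\dim X$.
\item Assume that $\dim U=n\ge2$ and that $H^0(X,\omega_X^{-j})\neq0$ for some $j>0$.
After shrinking the chart, the idempotent completion of $\db(X)/\cC$ is $\CC$-linearly equivalent to $\db(V,\alpha)$, where $V$ is a conjugate of $U$ and $\alpha\in\Br(V)$.
\end{enumerate}
\end{thm}

Call a smooth projective variety $X'$ a {\it twisted partner} of $X$ if there is a Fourier--Mukai equivalence $\db(X)\cong\db(X',\alpha)$ for some $\alpha\in\Br(X')$.

\begin{cor}[Corollary \ref{partners}]
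Let $X$ be as in Theorem \ref{main1}.
Up to conjugation and birational equivalence, the charts of $\db(X)$ of dimension $\dim X$ are exactly the twisted partners of $X$.
\end{cor}

Let us outline the proof.
A large group of automorphisms of $\CC$ acts on any chart and moves its hypersurfaces.
From this we produce an object of $\db(X)/\cC$ with $\dim U$ commuting, algebraically independent endomorphisms.
Their Koszul class is a non-zero composite of $\dim U$ maps vanishing on cohomology sheaves.
This bounds $\dim U$, as in the ghost arguments of Rouquier \cite{Rou08} and Olander \cite{Ola23}.
In the extremal case we pair the Koszul class with Serre duality, and an anticanonical section forces a family of point objects to split off.
To pass from homeomorphisms to isomorphisms we use the reconstruction theorem of Koll\'ar--Lieblich--Olsson--Sawin \cite{KLOS20} and its quasi-projective version by Castle--O'Gorman \cite{CO26}.
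Finally a discriminant, of the kind used by Mukai \cite{Muk87} for K3 surfaces, removes the Brauer class.
For other varieties with trivial canonical bundle we obtain only the birational statement of Theorem \ref{main2}(2), and we do not know whether Theorem \ref{main1} holds for them.

The paper is organized in three further sections.
Section 2 introduces charts and constructs the commuting endomorphisms.
Section 3 turns them into point objects and proves Theorem \ref{main2}.
Section 4 treats K3 surfaces and homogeneous varieties.

\section{Charts of spectra of derived categories}

The aim of this section is to extract algebraic data from a purely order-theoretic hypothesis.
We first fix our notation.

\begin{conv}
\begin{enumerate}[\rm(1)]
\item
Varieties are irreducible, and are over $\CC$ unless another field is named.
Throughout, $X$ is a smooth projective variety of dimension $n$ with canonical bundle $\omega$, and $\cT=\db(X)$.
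For a closed subset $Z$ of a variety $Y$, we write $\rD_Z(Y)\subseteq\db(Y)$ for the complexes supported on $Z$.
\item
We write $\thick(-)$ and $\Loc(-)$ for thick and localizing closures, $\vee$ for the join of thick subcategories, and $(-)^\natural$ for idempotent completion.
Orthogonals refer to $\Hom^*=\bigoplus_i\Hom(-,-[i])$.
The finitely generated thick subcategories are the compact elements of $\Th(\cT)$, so lattice isomorphisms preserve them.
Likewise, the closed subsets of a variety $U$ are the compact elements of the lattice $\Spcl(U)$ of specialization-closed subsets.
\item
All our categories carry their standard dg enhancements.
If $F$ lies in the idempotent completion of a triangulated category, then $F\oplus F[1]$ lies in the category itself \cite[Lemma 2.10]{Mat21}.
We identify $\Th((\cT/\cC)^\natural)$ with the lattice of thick subcategories of $\cT$ containing $\cC$ \cite[Propositions 2.9 and 2.11]{Mat21}.
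\end{enumerate}
\end{conv}

A thick subcategory is {\it prime} if there is a smallest thick subcategory properly containing it, and $\tsp(\cT)$ is the space of primes.
By Zorn's lemma every thick subcategory is an intersection of primes.
Thus $\Th(\cT)$ carries the same information as $\tsp(\cT)$ together with the supports of objects \cite[Theorem 2.8]{Mat21}.

\begin{dfn}
A {\it chart} $(\cC,U)$ of $\cT$ consists of a finitely generated thick subcategory $\cC$, a smooth quasi-affine variety $U$, and a lattice isomorphism
$$
\varphi:\Spcl(U)\xrightarrow{\cong}\{\cX\in\Th(\cT)\mid\cC\subseteq\cX\}.
$$
The {\it support} $\supp F\subseteq U$ of an object $F$ of $\cT$ or of $(\cT/\cC)^\natural$ is the closed subset corresponding to the thick subcategory it generates in $(\cT/\cC)^\natural$.
To {\it shrink} the chart is to replace it by $(\varphi(Z),U\setminus Z)$ for a closed subset $Z\subsetneq U$.
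\end{dfn}

By \cite[Lemma 2.15]{Mat21}, the primes containing $\cC$ are the subcategories
$$
\cQ_y:=\{F\in\cT\mid y\notin\supp F\}\qquad(y\in U).
$$
If $Y$ is smooth and projective and $\varphi:\Th(\db(Y))\to\Th(\cT)$ is an isomorphism, then each non-empty affine open subset $Y\setminus Z$ gives a chart $(\varphi(\rD_Z(Y)),Y\setminus Z)$, by the Hopkins--Neeman theorem \cite{Nee92}.

We shall use the following result.
The projective case is proved in \cite{KLOS20}.

\begin{thm}[{\cite{CO26}}]\label{top}
A homeomorphism between normal quasi-projective complex varieties of dimension at least two is induced by an isomorphism of the first with a conjugate of the second.
\end{thm}

Now fix a chart.
The letter $k$ always denotes a countable algebraically closed subfield of $\CC$ over which $X$ and a generator $q$ of $\cC$ are defined.
We enlarge $k$ when necessary.
Choose a dg $k$-algebra $\Lambda$ with $\Perf(\Lambda)=(\db(X_k)/\thick q)^\natural$.
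For a commutative $k$-algebra $R$, put $\Lambda_R=\Lambda\otimes_kR$.
Then $\Perf(\Lambda_R)=(\Perf(X_R)/\thick q_R)^\natural$.

For a field $k\subseteq l\subseteq\CC$, the support of an object of $\Perf(\Lambda_l)$ means the support of its base change to $\CC$.
Such a closed subset is said to be {\it defined over $l$}.

\begin{rem}\label{fields}
\begin{enumerate}[\rm(1)]
\item
Every closed subset of $U$ is defined over a finitely generated extension of $k$.
Only countably many are defined over a given countable field.
\item
If $F,G\in\Perf(\Lambda_l)$ and $\supp F\subseteq\supp G$, then $F\in\thick G$.
Indeed, restricting scalars from $\CC$ to $l$ shows that $F\in\Loc G$, and $F$ is compact.
\item
The group $\Aut(\CC/k)$ acts on $\cT$ by triangle equivalences preserving $\cC$.
Hence it acts on $U$ by homeomorphisms, compatibly with supports.
If $l'/l$ is finite and $F\in\Perf(\Lambda_{l'})$, then the support of the restriction of $F$ to $\Lambda_l$ is the finite union of the $\Aut(\CC/l)$-translates of $\supp F$.
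\end{enumerate}
\end{rem}

Our first lemma says that supports are semicontinuous in algebraic families.
The use of power series is borrowed from the theory of finite domination \cite{Ran95}.

\begin{lem}\label{semi}
Let $S=\operatorname{Spec}R$ be a smooth affine $k$-variety, and let $N\in\Perf(\Lambda_R)$ have zero fiber at some $b\in S(k)$.
If $s\in S(\CC)$ lies over the generic point, then $\supp N_s$ contains no non-empty closed subset defined over $k$.
\end{lem}

\begin{proof}
Let $\mathfrak m$ be the ideal of $b$ and put $\widehat\Lambda=\varprojlim\Lambda\otimes R/\mathfrak m^i=\Lambda[[t_1,\dots,t_d]]$.
As $N$ is perfect and $N\otimes_R^{\mathbf L}R/\mathfrak m^i=0$ for all $i$, the base change of $N$ to $\widehat\Lambda$ vanishes.
Suppose that $F\in\Perf(\Lambda)$ has $\supp F\subseteq\supp N_s$.
By Remark \ref{fields}(2), the base change of $F$ to $\widehat\Lambda\otimes_Rk(S)$ vanishes.
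But its base change to $\widehat\Lambda$ has cohomology modules $H^i(F)[[t_1,\dots,t_d]]$, which are torsion-free over $R$.
Hence $F=0$.
\end{proof}

Next we find a hypersurface of $U$ which moves well.
Given an object $G$ over the rational function field $k(t_1,\dots,t_d)$ and a tuple $t\in\CC^d$ algebraically independent over $k$, write $G_t$ for the corresponding object over $k(t)\subseteq\CC$.
From now on, ``independent'' means algebraically independent.

\begin{lem}\label{move}
After enlarging $k$, there is an object $G\in\Perf(\Lambda_{k(t_1,\dots,t_d)})$ whose supports $Z_t=\supp G_t$ have the following property.
Let $W'\subsetneq W\subseteq U$ be closed subsets defined over a countable field $l\supseteq k$, with $W$ irreducible of dimension $e\ge1$, and let $t$ be independent over $l$.
Then $W\not\subseteq Z_t$, and $Z_t\cap W$ has an irreducible component of dimension $e-1$ not contained in $W'$.
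\end{lem}

\begin{proof}
Take a countable algebraically closed field $k_1\subseteq\CC$ of infinite transcendence degree over $k$.
Only countably many pairs $(W,W')$ are defined over $k_1$.
Hence, for an embedding of $U$ in an affine space, a very general hyperplane section $Z$ satisfies the conclusion for all these pairs.
So does every $\Aut(\CC/k_1)$-translate of $Z$, and every finite union of such translates.

The set $Z$ is the support of an object over a finite extension $l'$ of $k_2(t)$, where $t$ is independent over $k_1$ and $k_2\subseteq k_1$ is algebraically closed of finite transcendence degree over $k$.
Let $G$ be the restriction of this object to $k_2(t)$.
Since $k_2$ is algebraically closed, $l'$ and $k_1(t)$ are linearly disjoint over $k_2(t)$.
So each $k_2(t)$-embedding of $l'$ in $\CC$ extends to an automorphism of $\CC$ fixing $k_1$.
By Remark \ref{fields}(3), $Z_t$ satisfies the conclusion for all pairs defined over $k_1$.

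Replace $k$ by $k_2$, and consider any $(W,W',l,t')$ as in the statement.
We may assume that $l$ is finitely generated over $k$.
An element of $\Aut(\CC/k)$ then carries $l$ into $k_1$ and $t'$ to $t$, which reduces us to the case just treated.
\end{proof}

\begin{dfn}
Put $O=k[s_1,\dots,s_m]$ and $K=k(s_1,\dots,s_m)$.
A {\it commuting family of rank $m$} is a dg $\Lambda_O$-module $M$ which is perfect over $\Lambda$ and satisfies $M_K:=M\otimes_OK\neq0$.
\end{dfn}

Write $P$ for the underlying $\Lambda$-module of $M$.
The Koszul complex of the operators $s_i\otimes1-1\otimes s_i$ on $P\otimes_kO$ resolves $M$.
In particular $M\in\Perf(\Lambda_O)$.
Here is the main result of this section.

\begin{prop}\label{family}
Let $(\cC,U)$ be a chart of dimension $m$.
After shrinking it and enlarging $k$, there is a commuting family of rank $m$.
\end{prop}

\begin{proof}
By induction on $j\le m$ we construct a commuting family $M$ of rank $j$ with $\dim\supp M_K\ge m-j$.
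Here $K$ is embedded in $\CC$ by an independent tuple $s$; the dimension does not depend on this choice.
For $j=0$ take $M=\Lambda$.
Suppose that $M$ is given and $j<m$.
Take $G$ as in Lemma \ref{move}, and a component $W$ of $\supp M_K$ of dimension $e\ge m-j$.

{\it Step 1: a one-parameter family with a zero fiber.}
Choose $a\in\CC^d$ independent over a countable field of definition of $W$ containing $k(s)$.
Then $W\not\subseteq Z_a$.
Next choose $(v,\tau)\in\CC^d\times\CC$ independent over a countable field of definition of $W$ and $W\cap Z_a$ containing $k(s,a)$.
Put $t=a+\tau v$ and $\Sigma=Z_t\cap\supp M_K$.
Lemma \ref{move} gives
$$
\dim(\Sigma\setminus Z_a)\ge e-1.
$$

The set $\Sigma$ is stable under $\Aut(\CC/k(s,t))$.
By Remark \ref{fields}(1),(3), it is the support of an object $N$ over $k(z,s,t)$, where $z$ is a finite tuple independent over $k(s,t)$.
Applying an element of $\Aut(\CC/k(s,t))$, we may assume that $z$ is independent over $k(s,a,v,\tau)$.
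By Remark \ref{fields}(2), over $k(z,s,t)$ the object $N$ lies in both $\thick M_K$ and $\thick G_t$.

Let $k'$ be the algebraic closure of $k(z,a,v)$.
Then $(s,\tau)$ is independent over $k'$.
The local ring $R=k'(s)[\tau]_{(\tau)}$ contains the field $k(z,s,t)$, because $t\equiv a$ modulo $\tau$ and $a$ is independent over $k(z,s)$.
So we may regard $N$ as an object over $R$, and its closed fiber lies in the thick closure of $G_a$.
Now replace $k$ by $k'$ and shrink $U$ to $U\setminus Z_a$.
With the new meanings of $\Lambda$, $O$ and $K$, we have $R=K[\tau]_{(\tau)}$ and an object
$$
N\in\thick(M_K\otimes_KR)\subseteq\Perf(\Lambda_R).
$$
Its closed fiber is zero, and its generic fiber has support of dimension at least $e-1$.

{\it Step 2: linearization.}
Let $\cX=\thick M_K$, a dg category over $K$.
The category $\thick(M_K\otimes_KR)$ is the idempotent completion of a Verdier quotient of
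$$
\cX\otimes_K\Perf(\PP^1_K)=\langle\cX\boxtimes\cO(-1),\cX\boxtimes\cO\rangle .
$$
Every object of the latter is the cone of a morphism $N_1\boxtimes\cO(-1)\to N_2\boxtimes\cO$.
Hence there are morphisms $\beta_0,\beta_1:N_1\to N_2$ in $\cX$ with
$$
N\oplus N[1]\cong\cone(\beta_0+\tau\beta_1:N_1\otimes_KR\to N_2\otimes_KR).
$$
The closed fiber vanishes, so $\beta_0$ is an isomorphism.
Put $x=-\beta_0^{-1}\beta_1\in\End(N_1)$.
The generic fiber of $N\oplus N[1]$ is then the cone of $\tau^{-1}-x$ on $N_1\otimes_KK(\tau)$.

{\it Step 3: clearing denominators.}
Morphisms between perfect $\Lambda_O$-modules commute with $-\otimes_OK$.
Therefore $N_1\oplus N_1[1]\cong M'\otimes_OK$ for some $M'\in\thick M$, and $f\cdot(x\oplus x[1])$ comes from an endomorphism $x'$ of $M'$ for some $0\ne f\in O$.
Represent $x'$ by a chain map on a cofibrant model, and let a new variable $s_{j+1}$ act by $x'$.
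This makes $M'$ a dg module over $\Lambda\otimes O[s_{j+1}]$.
It is perfect over $\Lambda$ because $M$ is.
Its generic fiber is the cone of $s_{j+1}-x'$ on $M'\otimes_OK(s_{j+1})$.
On setting $s_{j+1}=f/\tau$, this becomes a non-empty sum of shifts of the generic fiber of $N$.
Its support thus has dimension at least $m-j-1$, and the induction is complete.
\end{proof}

\section{Commuting families and point objects}

In this section we study commuting families by means of the geometry of $X$.
The lattice is used only through Proposition \ref{family}.

Let $M$ be a commuting family of rank $m$, and let $p:X_K\to X_k$ be the projection.
We identify $\rD(\Lambda)$ with $q^\perp\subseteq\dqc(X_k)$, and call its objects {\it local}.
Replacing $M$ by $M\oplus M[1]$, we may assume that $M_K$ is the image of an object $E\in\db(X_K)$.
Then $M_K$, viewed as a $\Lambda$-module, is the localization of $p_*E$.

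For a quasi-coherent sheaf $\cF$ on $X_K$, the Koszul complex of the operators $s_i\otimes1-1\otimes s_i$ on $p^*p_*\cF=\cF\otimes_kK$ gives a functorial exact sequence
$$
0\to p^*p_*\cF\to(p^*p_*\cF)^{\oplus m}\to\cdots\to p^*p_*\cF\to\cF\to0 .
$$
All its terms and syzygies are exact functors of $\cF$.
Applying it to complexes, we obtain a natural morphism
$$
u_G:G\to p^*p_*G[m]\qquad(G\in\db(X_K)),
$$
which is a composite of $m$ morphisms vanishing on cohomology sheaves.
For a morphism $r:p_*G\to W$ in $\dqc(X_k)$, we put $u(r):=p^*r[m]\circ u_G$.

\begin{lem}\label{koszul}
For local $W$ there is a natural isomorphism
$$
\Hom(E,p^*W[m])\cong\Hom(P,W)\otimes_OK .
$$
For $r\in\Hom(p_*E,W)=\Hom(M_K,W)$, it sends $u(r)$ to $r|_P\otimes1$.
In particular, the localization morphism $\lambda:p_*E\to M_K$ satisfies $u(\lambda)\neq0$.
\end{lem}

\begin{proof}
Since $p^*W\in(p^*q)^\perp$, we may compute in $\rD(\Lambda_K)$.
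By the Koszul resolution of $M$, the complex $\RHom_{\Lambda_O}(M,W\otimes_kO[m])$ is the Koszul complex of the operators $s_i\otimes1-1\otimes s_i$ on $\RHom_\Lambda(P,W)\otimes_kO$.
This resolves $\RHom_\Lambda(P,W)$.
With a suitable choice of sign, a morphism $\rho:P\to W$ corresponds to the composite of the Koszul class $M\to P\otimes_kO[m]$ with $\rho\otimes1$.
Tensoring with $K$ gives the first two assertions.

If $u(\lambda)=0$, then a non-zero element of $O$ kills $P\to M_K$.
Hence $H^*(P)\to H^*(P)\otimes_OK$ is zero, contrary to $M_K\ne0$.
\end{proof}

This already gives the first part of Theorem \ref{main2}.

\begin{thm}\label{dim}
Every chart of $\db(X)$ has dimension at most $n$.
Consequently, smooth projective varieties with isomorphic lattices of thick subcategories have the same dimension.
\end{thm}

\begin{proof}
Quasi-coherent sheaves on $X_K$ have injective dimension at most $n$.
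By a Cartan--Eilenberg resolution, a bounded complex is therefore an iterated extension of $n+1$ sums of shifts of injective sheaves.
A morphism to such a sum is determined by its effect on cohomology.
It follows that a composite of $n+1$ morphisms of bounded complexes, each vanishing on cohomology sheaves, is zero.
If there were a chart of dimension $m>n$, Proposition \ref{family} would give an $E$ with $u_E=0$.
This contradicts Lemma \ref{koszul}.
\end{proof}

From now on we assume $m=n$.
For $G\in\db(X_K)$, let $\Tr:\Hom(G,G\otimes\omega[n])\to K$ be the Serre trace.
It gives a duality
$$
\Hom(W',G\otimes\omega)\cong\Hom_K(\Hom(G,W'[n]),K)
$$
for every $W'\in\dqc(X_K)$, since both sides are cohomological, turn sums into products, and agree on compact objects.
A morphism $g:p_*G\to p_*G\otimes\omega$ on $X_k$, which need not be $K$-linear, has an adjoint $g^\flat:p^*p_*G\to G\otimes\omega$.
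We define
$$
\tr(g):=\Tr(g^\flat[n]\circ u_G)\in K .
$$
Note that $\tr(g)\ne0$ implies $u(g)\ne0$.

\begin{lem}\label{trace}
\begin{enumerate}[\rm(a)]
\item One has $\tr(g)=\sum_i\pm\tr(H^i(g))$.
\item Let $G$ be a sheaf and $G'$ a coherent subsheaf with $g(p_*G')\subseteq p_*G'\otimes\omega$. Then $\tr(g)$ is the sum of the traces on $G'$ and on $G/G'$.
\item If $G$ is supported on $Z_K$ for a closed subset $Z\subsetneq X_k$, then $\tr(g)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a), (b)
In (a), represent $G$ by a bounded complex $I$ of injective quasi-coherent sheaves.
As $p$ is flat, $p_*I\otimes\omega$ consists of injectives, so $g$ is a chain map.
It preserves the filtration by canonical truncations.
The Koszul resolution is exact and functorial, so in both cases $g^\flat[n]\circ u_G$ lifts to the filtered derived category.
The graded pieces of $G$ are perfect, and the assertions follow from the additivity of traces of filtered morphisms \cite[V.3.7]{Ill71}.

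(c)
We use induction on $\dim Z$, the empty case being trivial.
By (a), and by (b) applied to the powers of the ideal of $Z$, we may assume that $G$ is a sheaf on the reduced scheme $Z_K$.
Let $\pi:\widetilde Z\to Z\subseteq X_k$ be a resolution of singularities, and let $\pi^*$ denote the underived pullback.
The class $u_{\pi^*G}$ lies in an $\Ext^n$ of sheaves on a smooth scheme of dimension less than $n$, so it is zero.
The functor $\mathbf R\pi_*$ commutes with the construction of $u$.
Hence $\mathbf R\pi_*\pi^*g$ has trace zero.

The higher direct images of $\pi^*G$, and the kernel and cokernel of $G\to\pi_*\pi^*G$, inherit morphisms from $g$.
They are supported over a closed subset of $Z$ of smaller dimension, so these morphisms have trace zero by induction.
Now (a) and (b) give $\tr(g)=0$.
\end{proof}

For compact $F\in\dqc(X_k)$, the space $\Hom(F,p_*G)=\Hom(p^*F,G)$ is finite-dimensional over $K$, and hence has finite length over $\End(p_*G)$.
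In other words, $p_*G$ is {\it endofinite}.
We recall the following facts from \cite{KR01, Kra00}.
\begin{itemize}
\item Direct summands of endofinite objects are endofinite.
\item An endofinite object is, in an essentially unique way, a direct sum of indecomposable objects with local endomorphism rings.
\item An endofinite object is pure-injective. Thus a morphism into it is zero once it vanishes on all morphisms from compact objects. Moreover, its endomorphism ring is that of an injective object of a Grothendieck category, so each left ideal not contained in the Jacobson radical contains a non-zero idempotent.
\end{itemize}

The next proposition is the key to the paper.
Until the end of this section, {\it we assume that there is a non-zero section $\eta\in H^0(X_k,\omega^{-j})$ with $j>0$.}

\begin{prop}\label{split}
Let $G\in\db(X_K)$ and let $r:p_*G\to W$ be a morphism in $\dqc(X_k)$ with $u(r)\neq0$.
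Then $r$ is a split monomorphism on some non-zero direct summand of $p_*G$.
\end{prop}

\begin{proof}
Put $\cN=\{h\circ r\mid h:W\to p_*G\otimes\omega\}$.
By Serre duality, some $g\in\cN$ has $\tr(g)\ne0$.
Suppose that the conclusion fails.
Then the left ideal $\Hom(W,p_*G)\circ r$ of $\End(p_*G)$ contains no non-zero idempotent, so it lies in the Jacobson radical $J$.

Let $\cF$ be a cohomology sheaf of $G$.
Choose a line bundle $\cL$ on $X_k$ such that $\cF\otimes\cL$ is globally generated.
Its space of sections has finite length over $\End(p_*G)$, so $J^N$ acts as zero on $\cF$ for some $N$.
Define a descending chain of subsheaves by
$$
\cF_0=\cF,\qquad\cF_{i+1}=\sum_{g\in\cN}g(\cF_i)\otimes\omega^{-1}.
$$
They are stable under $K$ because $K\cN=\cN$, so they are coherent sheaves on $X_K$.
Each $g\in\cN$ preserves this chain and induces zero on $\cF_i/\cF_{i+1}$.

For $g_1,\dots,g_j\in\cN$, the composite $\eta g_j\cdots g_1$, with the evident twists, is an endomorphism of $p_*G$ factoring through $r$.
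Hence it lies in $J$.
Since $\eta$ commutes with all morphisms, $\eta^N$ annihilates $\cF_{jN}$.
So $\cF_{jN}$ is supported over the zero locus of $\eta$.
Lemma \ref{trace} now gives $\tr(g)=0$ for all $g\in\cN$, a contradiction.
\end{proof}

\begin{prop}\label{brick}
There are a local object $C$ and a decomposition $E=B\oplus E'$ in $\db(X_K)$ with the following properties.
\begin{enumerate}[\rm(1)]
\item The object $p_*B$ is a non-empty finite sum of shifts of $C$, and $\Hom^*(p_*E',C)=0$.
\item The graded ring $\Hom^*(C,C)$ is a division ring $D$ in degree zero. It is finite over its center $\kappa$, which is finitely generated of transcendence degree $n$ over $k$.
\item One has $C\otimes\omega\cong C$, and $C$ is not supported on a proper closed subset of $X_k$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $p_*E=\bigoplus_iC_i$ with $C_i$ indecomposable.
Proposition \ref{split}, applied to $\lambda$, shows that one of the $C_i$ is local.
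Call it $C$.

\begin{claim*}
Every non-zero morphism $r:p_*E\to C[a]$ has $u(r)\ne0$.
\end{claim*}

Consider the $O$-linear map $\rho:K\to\Hom(P,C[a])$ given by $c\mapsto(r\circ c)|_P$.
If $u(r)=0$, then $\rho(1)$ is torsion by Lemma \ref{koszul}, and hence so is every $\rho(c)$.
Say $f\rho(c)=0$ with $0\ne f\in O$.
The target has finite length over $\End(C)$, whose action commutes with that of $O$.
So $\ker f^N=\ker f^{N+1}$ for some $N$.
As $f^{N+1}$ kills $\rho(c/f^N)$, we get $\rho(c)=f^N\rho(c/f^N)=0$.
Every morphism from a perfect $\Lambda$-module to $M_K$ factors through some $c|_P$.
Thus $r$ vanishes on morphisms from compact objects, and $r=0$.
This proves the claim.

By the claim and Proposition \ref{split}, a non-zero morphism $C_i\to C[a]$ is a split monomorphism, and hence an isomorphism.
The object $C$ is bounded, so it is not isomorphic to a non-trivial shift of itself.
Therefore $\Hom^*(C,C)$ is a division ring $D$ in degree zero.
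Write $p_*E=C'\oplus C''$, where $C''$ collects those $C_i$ which are shifts of $C$.
Then $\Hom^*(C',C)=0$.
The sum $C''$ is finite: by the claim $u_E$ has a non-zero component in each of its summands, and $E$ is compact.

Let $E'\to E\to B$ be the localization triangle in $\dqc(X_K)$ with $E'\in\Loc(p^*C')$ and $B\in(p^*C')^\perp$.
Then $p_*E'\in\Loc(C')$ and $p_*B\in C'^\perp$.
So $p_*$ turns this triangle into the split triangle $C'\to p_*E\to C''$.
In particular $E'$ and $B$ have bounded coherent cohomology.

The claim and the naturality of $u$ give $u_B\neq0$.
By Serre duality there is a morphism $g:C''\to C''\otimes\omega$ with $\tr(g)\ne0$.
Lemma \ref{trace}(c) yields the assertion on the support of $C$.
Proposition \ref{split}, applied to $g$, shows that $C$ is a shift of $C\otimes\omega$, and the shift is zero by boundedness.
This proves (3).

By its Koszul resolution, $E'$ lies in $\thick(p^*C')$.
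Since $\Hom^*(C',C''\otimes\omega)=0$, we get $\Hom^*(E',B\otimes\omega)=0$.
Hence $\Hom^*(B,E')=0$, the triangle splits, and (1) follows.

Finally, $K$ acts on an isotypic part of $C''$, which gives an embedding $K\to\mathrm M_b(D)$ for some $b\ge1$.
For a suitable compact $F$, the $\mathrm M_b(D)$-module $\Hom(F,C^{\oplus b})$ is non-zero and finite-dimensional over $K$.
So the simple module $D^b$ is finite-dimensional over $K$, and $D^{\mathrm{op}}$ embeds in a matrix algebra over $K$.
By Kaplansky's theorem on rings with a polynomial identity, $D$ is finite over $\kappa$.
The commutative subring $K\kappa\subseteq\mathrm M_b(D)$ is finite over both $K$ and $\kappa$, and so is any of its residue fields.
This proves (2).
\end{proof}

For local $W$, let $H(W)=\Hom^*(W,C)$.
This is a graded $D$-vector space, of finite dimension if $W\in\Perf(\Lambda)$.
As $\RHom(C,C)$ is quasi-isomorphic to $D$, the $D$-dual of $\RHom(-,C)$ is a dg functor $\Psi:\Perf(\Lambda)\to\Perf(D)$.

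\begin{prop}\label{residue}
The functor $\Psi$ induces an equivalence
$$
(\Perf(\Lambda)/\ker\Psi)^\natural\xrightarrow{\cong}\Perf(D).
$$
\end{prop}

\begin{proof}
The ring $O$ acts $D$-linearly on $H(P)$, which is finite-dimensional over $\kappa$.
So $H(P)$ is the direct sum of a $K$-vector space $N$ and a module killed by some $0\ne f_0\in O$.
Since $M_K$ is a telescope of copies of $P$ and $C$ is pure-injective, restriction to $P$ identifies
$$
H(p_*B)=H(M_K)=\Hom_O(K,H(P))=N.
$$
In particular $N\ne0$.
Call a homogeneous $D$-linear map $H(F')\to H(F)$ {\it realizable} if it is induced by an element of $\Hom^*(F,F')$.
Let $F\in\Perf(\Lambda)$.

(a) {\it For each homogeneous $D$-linear $a:N\to H(F)$, there is $0\neq f\in f_0O$ such that $af:H(P)\to H(F)$ is realizable.}
Indeed, $a$ comes from an element of $\Hom^*(F,p_*B)$ by Proposition \ref{brick}(1).
This group is a direct summand of $\Hom^*(F,M_K)=\Hom^*(F,P)\otimes_OK$.
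Clear denominators and multiply by $f_0$.

(b) {\it For each homogeneous $D$-linear $b:H(F)\to N$, there is $0\ne f\in O$ such that $fb:H(F)\to H(P)$ is realizable.}
A basis of $H(F)$ gives a morphism from $F$ to a finite sum $\widehat F$ of shifts of $C$ which is an isomorphism under $H$.
By Lemma \ref{koszul}, the functor $W\mapsto\Hom^*(P,W)\otimes_OK$ has the direct summand $\Hom^*(B,p^*W[n])$.
The $K$-dual of this summand is $\Hom^*(W,p_*B\otimes\omega)$.
So $F\to\widehat F$ induces an isomorphism on the summand, by Proposition \ref{brick}(1),(3).
For $W=\widehat F$ the summand is the whole group, because every element has the form $u(r)$ with $r$ factoring through $p_*B$.
Hence
$$
\Hom^*(P,F)\otimes_OK\to\Hom^*(P,\widehat F)\otimes_OK=\Hom^*_D(H(F),N)
$$
is surjective.
Again clear denominators and multiply by $f_0$.

Now let $\theta:H(F')\to H(F)$ be $D$-linear of degree zero, with $F,F'\in\Perf(\Lambda)$.
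Let $A$ be the finite-dimensional $\kappa$-algebra of degree zero endomorphisms of $H(F')$.
Let $I\subseteq A$ be the $k$-subspace of those $w$ for which both $w$ and $\theta w$ are realizable.
The algebra $A$ is spanned by composites $ab$ with $b:H(F')\to N$ and $a:N\to H(F')$.
By (a) and (b), for each such pair there is $f\ne0$ with $af^ib\in I$ for all $i\ge1$.
As $f$ is invertible on $N$, the identity of $N$ is a $\kappa$-linear combination of these powers.
Thus $\kappa I=A$.
Since $k$ is infinite, $I$ is Zariski dense in $A$, and it contains an invertible element $w$.
A morphism realizing $w$ has its cone in $\ker\Psi$.
So $\theta=(\theta w)w^{-1}$ comes from a morphism of $\Perf(\Lambda)/\ker\Psi$.

The induced functor is therefore full, and it is conservative by construction.
If it kills a morphism $F\to F'$, then it sends $F'\to\cone(F\to F')$ to a split monomorphism.
By fullness and conservativity the latter morphism is itself a split monomorphism, so $F\to F'$ is zero.
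Thus the functor is fully faithful.
Its image is non-zero, and hence generates $\Perf(D)$.
\end{proof}

Let $\cA$ be an Azumaya algebra on a smooth quasi-affine variety $V$.
Supports give an isomorphism $\Th(\Perf(\cA))\cong\Spcl(V)$.
Indeed, $F\in\Perf(\cA)$ and $F\otimes_{\cO_V}\cA$ generate the same thick subcategory when $V$ is affine, so this case follows from \cite{Nee92}; we shall only need open subsets of such $V$, which are obtained by localization.
For a closed point $v\in V$, write $k_v$ for the simple $\cA$-module at $v$.

We can now prove the main theorem of this section.

\begin{thm}\label{generic}
Assume that $H^0(X,\omega^{-j})\ne0$ for some $j>0$, and let $(\cC,U)$ be a chart of dimension $n$.
After shrinking it, there are a smooth quasi-affine variety $V$, an Azumaya algebra $\cA$ on $V$, and a $\CC$-linear dg equivalence
$$
(\cT/\cC)^\natural\cong\Perf(\cA).
$$
It induces a homeomorphism $V\cong U$, by which we identify the two spaces.
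Moreover, there is a perfect complex $\cB$ on $X\times V$ with fibers $B_v^{\oplus r}$, where $r^2$ is the rank of $\cA$, such that the following hold for closed points $v,w\in V$.
\begin{enumerate}[\rm(1)]
\item The complex $\cB$ is the kernel of a fully faithful functor $\rD(\cA)\to\dqc(X)$ sending $k_v$ to $B_v$. In particular, $\Ext^*(B_v,B_w)\cong\Ext^*_V(\cO_v,\cO_w)$.
\item One has $B_v\in\cC^\perp$, $\supp B_v=\{v\}$ and ${}^\perp B_v=\cQ_v$.
\item For very general $v$, one has $B_v\otimes\omega\cong B_v$, and the cohomology sheaves of $B_v$ are not all supported over a proper closed subset of $X_k$.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{family}, the preceding results apply.
We have two presentations of $\Perf(D)$ as a filtered colimit of dg categories over $k$.
The first, by Proposition \ref{residue}, consists of the categories $(\Perf(\Lambda)/\cX)^\natural$ with $\cX\subseteq\ker\Psi$ finitely generated.
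The second consists of the categories $\Perf(\cA)$, where $\cA$ runs through the restrictions of an Azumaya model of $D$ to smaller and smaller smooth affine models of $\kappa$.

Each of these categories is, up to summands, the quotient of the derived category of a smooth projective variety by one object.
For $\Perf(\cA)$, use a smooth compactification of the Severi--Brauer scheme and \cite{Ber09}.
Hence they are all homotopically finitely presented, by \cite{TV07} and \cite[Proposition 2.8]{Efi20}.
It follows that there are terms $\cP,\cP'$ of the first system, terms $\cR,\cR'$ of the second, and dg functors
$$
\cP\xrightarrow{a}\cR\xrightarrow{b}\cP'\xrightarrow{c}\cR'
$$
over $\Perf(D)$, such that $ba$ and $cb$ are isomorphic to the transition functors.
These transition functors are localizations with finitely generated kernels $\cS\subseteq\cP$ and $\cS'\subseteq\cR$.
Then $b$ and $c$ induce functors in both directions between
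$$
(\cR/\thick(a\cS,\cS'))^\natural\quad\text{and}\quad(\cP'/\thick(b\cS'))^\natural .
$$
They are mutually inverse, as one sees after composing with the localization functors from $\cR$ and from $\cP$.
The left-hand side is $\Perf(\cA)$ over an open subset of a model of $\kappa$.
This subset is non-empty, because the functor to $\Perf(D)$ factors through it.
The right-hand side is the idempotent completed quotient of $\Perf(\Lambda)$ by a finitely generated thick subcategory.
Base change to $\CC$ gives the equivalence.
The resulting isomorphism $\Spcl(V)\cong\Spcl(U)$ gives the homeomorphism.

The right adjoint $\Phi:\rD(\cA)\to\dqc(X)$ of the localization functor is fully faithful and preserves sums.
Let $\cB$ be its kernel.
For $F\in\cT$, the direct image of $F^\vee\otimes\cB$ on $V$ is dual to the image of $F$ in $\Perf(\cA)$, and so it is perfect.
Hence $\cB$ is perfect.
Put $B_v=\Phi(k_v)$.
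Then (1) holds, and (2) follows by adjunction.

Over $k$, the functor $\Phi$ sends $D$ to $C$.
If $v$ lies over the generic point of the $k$-model of $V$, the assertion on supports thus follows from Proposition \ref{brick}(3).
Moreover $k_v$ is a module over $D\otimes_k\CC$, so $B_v\in\Loc(C\otimes_k\CC)$.
This subcategory is stable under $\otimes\,\omega$ and lies in the image of $\Phi$.
Hence $B_v\otimes\omega=\Phi(N)$ for some $N\in\Perf(\cA)$.
Serre duality gives $\Ext^i(k_w,N)\cong\Ext^{n-i}(k_v,k_w)^\vee$, so $N$ is supported at $v$.
As $\End(N)=\CC$ and $N$ has no negative self-extensions, it is a shift of $k_v$ \cite[Lemma 4.5]{Huy06}.
The shift is zero by the same formula.
\end{proof}

\begin{cor}\label{bir}
In Theorem \ref{generic}, assume that $n\ge2$.
Then $V$ is isomorphic to a conjugate of $U$.
If $-K_X$ is big, then $V$ is birational to $X$.
In particular, in this case any smooth projective variety $Y$ with $\Th(\db(Y))\cong\Th(\db(X))$ is birational to a conjugate of $X$.
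\end{cor}

\begin{proof}
The first assertion is Theorem \ref{top}.
Suppose that $-K_X$ is big.
Over $k$, write a multiple of it as the sum of an ample divisor and an effective divisor $Z$.
For very general $v$, some component $W$ of the support of a cohomology sheaf $\cF$ of $B_v$ is not contained in $Z$.
Taking determinants in $\cF\otimes\omega\cong\cF$ shows that $\omega$ is torsion on the normalization of $W$.
But $-K_X$ is big on $W$, so $W$ is a point.
Consider any other component of the support of $B_v$ in $X$ passing through this point.
It is not contained in $Z$ either, so it is the same point.
As $B_v$ is indecomposable, it is supported at one point $x(v)$, and it is a shift of $\cO_{x(v)}$ by \cite[Lemma 4.5]{Huy06}.
The support of $\cB$ thus defines a rational map $V\dashrightarrow X$.
It is injective on very general points by Theorem \ref{generic}(1), hence birational.
\end{proof}

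\section{Derived categories of K3 surfaces and homogeneous varieties}

In this section, $X$ is a K3 surface or a homogeneous projective variety of dimension $n\ge2$.
In the second case $X=A\times Q$, with $A$ an abelian variety and $Q$ a flag variety \cite{BR62}.
In both cases $\omega^{-1}$ is globally generated, so Theorem \ref{generic} applies.
Our first task is to compactify the variety $V$ which it provides.

\begin{lem}\label{k3}
Let $X$ be a K3 surface, and let $V$ come from a chart of dimension two.
Then $V$ is birational to a K3 surface which is a twisted partner of $X$.
\end{lem}

\begin{proof}
Fix a stability condition in Bridgeland's distinguished component which is generic for every Mukai vector.
Each $B_v$ has no negative self-extensions and $\dim\Ext^1(B_v,B_v)=2$.
By Mukai's lemma, all its stable factors are spherical, except for at most one factor $B'_v$, whose Mukai vector is isotropic; see \cite[Proposition 2.9]{HMS08} and \cite[Section 2]{BB17}.
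Spread out the filtration of a very general $B_v$.
Stability is an open condition \cite{Tod08} and spherical objects are rigid.
So we obtain a dominant generically finite morphism $V'\to V$ over which the family $B_v$ is filtered by constant families and, possibly, a family of objects $B'_v$.

Suppose first that $B'_v$ occurs.
Its moduli space $X'$ is a K3 surface, and a twisted universal family $\cU$ induces an equivalence $\db(X)\cong\db(X',\alpha)$ \cite[Section 7]{BM14}.
Since $B_v$ determines $B'_v$, we get a rational map $f:V\dashrightarrow X'$.
Shrink $V$, choose a smooth projective compactification $\overline V$ on which $f$ is a morphism, and extend $\cB$ to $X\times\overline V$.

For a perfect complex $\cE$ on $X\times\overline V$, the class $\ch_2(\cE)$ induces maps
$$
\cE^*:H^{2,0}(X)\to H^{2,0}(\overline V),\qquad\cE_*:H^{2,0}(\overline V)\to H^{2,0}(X),
$$
which are adjoint for the natural hermitian forms.
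The map $\cE^*$ is additive in $\cE$, vanishes for constant families, and can be computed after pulling back to $V'$.
Thus $\cB^*=r\mu f^*\cU^*$ for an integer $\mu$, where $\cU^*:H^{2,0}(X)\to H^{2,0}(X')$ is the isometry induced by $\cU$.
Therefore
$$
\cB_*\cB^*=r^2\mu^2\deg f,
$$
where $\deg f=0$ if $f$ is not dominant.
If $B'_v$ does not occur, the same reasoning gives $\cB^*=0$.

On the other hand, $\cB^*\cB_*$ is induced by the convolution of $\cB^\vee$ and $\cB$ over $X$.
By Theorem \ref{generic}(1), the restriction of this convolution to $V\times V$ is a vector bundle of rank $r^2$ on the diagonal, placed in degree two.
Cycles supported over the boundary of either factor act as zero on $H^{2,0}(\overline V)$.
Hence $\cB^*\cB_*=r^2$.

Finally, $H^{2,0}(\overline V)\ne0$.
Indeed, the image under $\cB^*$ of the symplectic form of $X$ is, at $v$, a non-zero multiple of the Serre pairing on $T_vV=\Ext^1(B_v,B_v)$; see \cite[Chapter 10]{HL10}.
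As $H^{2,0}(X)$ is one-dimensional, we conclude that $\cB_*\cB^*=r^2$.
So $B'_v$ occurs and $\deg f=1$.
\end{proof}

For $X=A\times Q$, put $\Gamma=A\times\widehat A\times\Aut^0(Q)$.
This connected algebraic group acts on the objects of $\cT$ by automorphisms of $X$ and by tensoring with line bundles.

\begin{lem}\label{homog}
Let $X=A\times Q$, and let $V$ come from a chart of dimension $n$.
For very general $v$, the $\Gamma$-orbit of $B_v$ is parametrized by a homogeneous projective variety $X'$ which has a dense open subset in common with $V$.
The twisted universal family $(B_x)_{x\in X'}$ induces an equivalence $\db(X',\alpha)\cong\db(X)$.
\end{lem}

\begin{proof}
The simple complexes without negative self-extensions form an algebraic space \cite{Lie06}.
By Theorem \ref{generic}(1), $V$ is an open subspace of it.
Put $B=B_v$, let $\Gamma_B$ be its stabilizer, and set $X'=\Gamma/\Gamma_B$.
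Then $\dim X'\le n$.

As in the proof of Corollary \ref{bir}, $\omega$ is numerically trivial on the support of $B$ in $X$.
This support is connected and $-K_Q$ is ample, so it lies in a single fiber $A\times\{z\}$.
Hence $\Gamma_B\subseteq\Gamma_z:=A\times\widehat A\times\Pi$, where $\Pi$ is the parabolic subgroup fixing $z$.

We check that $\Gamma_B\cap(A\times\widehat A)$ has dimension at most $\dim A$.
This group fixes a non-zero cohomology sheaf of the direct image of $B$ on $A$.
A sufficiently ample twist followed by the Fourier--Mukai transform turns that sheaf into a vector bundle on $\widehat A$, and identifies the groups $A\times\widehat A$ acting on the two sides \cite[Chapter 9]{Huy06}.
The stabilizer of a vector bundle meets $\operatorname{Pic}^0(\widehat A)$ in a finite group, as one sees from determinants.
This gives the bound.

Thus the irreducible variety $\Gamma_z/\Gamma_B$, of dimension at most $\dim A$, contains a projective $(A\times\widehat A)$-orbit of dimension at least $\dim A$.
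The two coincide.
So $X'$ is a bundle over $Q$ with projective fibers, and it is projective of dimension $n$.
In particular it is open in the moduli space.
Any two points of $X'$ can be moved into $V$ by one element of $\Gamma$.
Therefore $\Ext^*(B_x,B_{x'})\cong\Ext^*(\cO_x,\cO_{x'})$ for all $x,x'\in X'$.
Also $B_x\otimes\omega\cong B_x$.
The Bondal--Orlov--Bridgeland criterion, in its twisted form \cite[Theorem 3.2.1]{Cal00}, finishes the proof.
\end{proof}

Every affine open subset of a twisted partner is a chart.
Together with Corollary \ref{bir}, the two lemmas give the converse.

\begin{cor}\label{partners}
A variety of dimension $n$ is birational to a chart of $\db(X)$ if and only if it is birational to a conjugate of a twisted partner of $X$.
\end{cor}

So far we have used one chart at a time.
We now use the whole lattice to go from birational maps to isomorphisms.

\begin{prop}\label{twisted}
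Let $Y$ be a smooth projective variety with $\Th(\db(Y))\cong\Th(\cT)$.
Then a conjugate of $Y$ is a twisted partner of $X$.
Moreover, $Y$ is a K3 surface if $X$ is, and $Y$ is homogeneous if $X$ is.
\end{prop}

\begin{proof}
Let $\varphi:\Th(\db(Y))\to\Th(\cT)$ be an isomorphism.
By Theorem \ref{dim}, $\dim Y=n$.
Apply Theorem \ref{generic} to an affine open subset of $Y$, and identify $V$, as a topological space, with an open subset $Y\setminus Z$.

{\it The homogeneous case.}
For $y\in Y$, let $\cQ_y$ be the image under $\varphi$ of the prime consisting of the complexes which vanish at $y$.
This agrees with our earlier notation on each chart.
Let $v\in V$ be a closed point.
By Theorem \ref{generic}(2), $\varphi^{-1}(\thick B_v)$ is a non-zero subcategory of $\rD_Z(Y)\oplus\rD_{\{v\}}(Y)$ meeting $\rD_Z(Y)$ in zero.
So it equals $\rD_{\{v\}}(Y)$, and
\begin{equation}\label{point}
B_v\notin\cQ_y\iff y=v\qquad(y\in Y).
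\end{equation}

Take $X'$ as in Lemma \ref{homog} and a closed point $x\in X'$.
Since $B_x\ne0$, there is a closed point $y\in Y$ with $B_x\notin\cQ_y$.
We claim that $\cQ_y={}^\perp B_x$.
Choose an affine neighborhood $Y\setminus Z'$ of $y$ and a generator $q'$ of $\varphi(\rD_{Z'}(Y))$.
In the corresponding chart, the family $(\gamma^{-1}q')_{\gamma\in\Gamma}$ has zero fiber at the identity.
Apply Lemma \ref{semi} over a field of definition of this family and of $\{y\}$.
It shows that $\gamma^{-1}q'\in\cQ_y$ for very general $\gamma$.
The prime $\gamma\cQ_y$ then contains $q'$, so it equals $\cQ_{y'}$ for some $y'\in Y$.
For very general $\gamma$ we also have $\gamma x\in V$.
As $B_{\gamma x}\notin\cQ_{y'}$, \eqref{point} gives $y'=\gamma x$.
Thus $\gamma\cQ_y={}^\perp B_{\gamma x}$, and the claim follows.

We have obtained an injection $x\mapsto y(x)$ on closed points with $\cQ_{y(x)}={}^\perp B_x$.
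It is surjective: for a closed point $y$, the non-zero subcategory $\varphi(\rD_{\{y\}}(Y))$ is not contained in some ${}^\perp B_x$, which forces $y=y(x)$.
The closed subsets of $X'$ are the sets $\{x\mid F\notin{}^\perp B_x\}$ with $F\in\cT$, and those of $Y$ are the sets $\{y\mid F\notin\cQ_y\}$.
So $X'$ and $Y$ are homeomorphic, and Theorem \ref{top} applies.

{\it The K3 case.}
By Corollary \ref{bir} and Lemma \ref{k3}, $Y$ is birational to a K3 surface $Y_0$ which is conjugate to a twisted partner of $X$.
Hence there is a sequence of blow-ups $\pi:Y\to Y_0$.
Put $\cK=\varphi(\ker\mathbf R\pi_*)$.
This subcategory is finitely generated, and $\varphi$ induces an isomorphism $\Th(\db(Y_0))\cong\Th(\cT/\cK)$.
We must show that $\cK=0$.

Let $\Theta$ be an autoequivalence of $\db(Y_0)$.
The subcategories $\Theta\rD_{Z'}(Y_0)$, with $Y_0\setminus Z'$ affine, give charts $(\cC,U)$ of $\cT$ with $\cK\subseteq\cC$.
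After shrinking, Theorem \ref{generic} provides an object $B_{\Theta,y}\in\cC^\perp$ with support $\{y\}$ for each closed point $y$ of a dense open subset $Y_0\setminus Z'$.
As $\omega$ is trivial, this object is orthogonal to $\cC$ on both sides.
Therefore $\cK\vee\thick B_{\Theta,y}$ meets $\cC$ exactly in $\cK$.
It thus corresponds to a non-zero subcategory of $\Theta\rD_{Z'}(Y_0)\oplus\Theta\rD_{\{y\}}(Y_0)$ meeting the first summand in zero, that is, to $\thick(\Theta\cO_y)$.

Let $\cL$ be very ample on $Y_0$.
Take for $\Theta$ the identity and the spherical twists along $\cO$, $\cL$ and $\cL^2$, and choose one point $y$ suitable for all four.
The twist of $\cO_y$ along $\cL^i$ is the cone of $\cL^i\to\cO_y$.
Hence the four objects $\Theta\cO_y$ generate $\cO\oplus\cL\oplus\cL^2$, and so all of $\db(Y_0)$ \cite{Orl09}.
If $\cX$ is the thick closure of the four objects $B_{\Theta,y}$, we get $\cK\vee\cX=\cT$.
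But $\cK$ and $\cX$ are orthogonal on both sides, and $\cT$ is indecomposable \cite[Proposition 3.10]{Huy06}.
Since $\cX\ne0$, we conclude that $\cK=0$.
\end{proof}

It remains to remove the twist.
Let $N(X)$ be the subgroup of the topological K-group $K^0_{\mathrm{top}}(X)$ consisting of the classes whose Chern character is a sum of Hodge classes.
Let $\delta(X)$ be the absolute value of the determinant of the Euler form on $N(X)$.

\begin{lem}\label{disc}
Let each of $X$ and $X'$ be a K3 surface or homogeneous, and suppose that there is a Fourier--Mukai equivalence $\db(X)\cong\db(X',\alpha)$.
Then $\delta(X)\ge\delta(X')>0$, and equality of the first two implies $\alpha=0$.
\end{lem}

\begin{proof}
The group $H^*(X',\ZZ)$ is torsion-free, so $\alpha$ is the exponential of a class $\beta\in H^2(X',\QQ)$.
Multiplication by a topological twisted line bundle identifies the twisted topological K-group with $K^0_{\mathrm{top}}(X')$ and preserves the Euler form.
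It takes the Hodge classes to
$$
N_\beta=\{w\in K^0_{\mathrm{top}}(X')\mid e^\beta\ch(w)\text{ is a sum of Hodge classes}\};
$$
see \cite{HS05} and \cite[Theorem 1.2]{Hot22}.
The equivalence therefore induces an isometry $N(X)\cong N_\beta$.

Filter $K^0_{\mathrm{top}}(X')$ by the degree of the leading term of $\ch$.
The graded pieces are the groups $H^{2i}(X',\ZZ)$, and $\gr^iN_\beta$ has finite index in the group $\Hdg^i$ of integral Hodge classes.
For $\beta=0$ the index is one.
Indeed, $\ch$ identifies $K^0_{\mathrm{top}}$ with the even integral cohomology for K3 surfaces and abelian varieties, and the case of $A\times Q$ follows by multiplying by structure sheaves of Schubert varieties.

The Euler form pairs the $i$th and $i'$th steps of the filtration to zero if $i+i'>n$.
For $i+i'=n$ it induces, up to sign, the cup product on $\Hdg^i\times\Hdg^{i'}$, which is non-degenerate by the Hodge--Riemann relations.
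Hence $\delta(X')>0$ and
$$
\delta(X)=\delta(X')\prod_i[\Hdg^i:\gr^iN_\beta]^2 .
$$
If $\delta(X)=\delta(X')$, then $N_\beta$ contains a class $w$ of rank one.
Then $\beta+c_1(w)$ is a rational Hodge class, which means that $\alpha=0$.
\end{proof}

\begin{thm}\label{torelli}
The conditions {\rm(i)}, {\rm(ii)} and {\rm(iii)} of Theorem \ref{main1} are equivalent.
\end{thm}

\begin{proof}
The implications (iii) $\Rightarrow$ (ii) $\Rightarrow$ (i) are clear.
Assume (i).
Among the conjugates of $X$, choose $X_0$ with the positive integer $\delta(X_0)$ as small as possible.
By Proposition \ref{twisted}, there is an equivalence $\db(X_0)\cong\db(Y_0,\alpha)$ with $Y_0$ a conjugate of $Y$, and $Y_0$ is again a K3 surface or homogeneous.
Applying the proposition with $Y_0$ in the role of $X$, we find that some conjugate $X_1$ of $X$ is a twisted partner of $Y_0$.
Lemma \ref{disc} and the choice of $X_0$ give
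$$
\delta(X_0)\ge\delta(Y_0)\ge\delta(X_1)\ge\delta(X_0).
$$
So equality holds, and $\alpha=0$.
Conjugating $X_0$ back to $X$ yields (iii).
\end{proof}

Our final example shows that the assumption on the dimension is needed.

\begin{ex}\label{ell}
Let $X$ be an elliptic curve.
A non-zero proper thick subcategory of $\db(X)$ is generated by a non-empty set of stable sheaves of one slope $\mu\in\QQ\cup\{\infty\}$, and it determines this set; see \cite{HO22}.
For every $\mu$, the stable sheaves of slope $\mu$ form a set of the cardinality of $\CC$.
Hence all complex elliptic curves have isomorphic lattices of thick subcategories.
On the other hand, an elliptic curve is its own only Fourier--Mukai partner, and the curves with $j$-invariants $0$ and $1728$ are not conjugate.
So (i) does not imply (iii) in dimension one.
\end{ex}

\end{document}
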